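\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\div}{\operatorname{div}}

\title{Noisy gradient descent for the logarithmic energy on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

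\begin{abstract}
Armentano, Beltr\'an and Shub proposed attacking Smale's Seventh Problem by running gradient descent from the zeros of a random elliptic polynomial. We prove that, once a small amount of noise is added, this procedure comes within $\eps n$ of the minimal logarithmic energy in a time that depends on $\eps$ but not on the number $n$ of points. A discretized version reaches a gap $o(n)$ in polynomially many steps. The main step is a logarithmic Sobolev inequality for the Coulomb gas on the sphere, with defect $\eps n$ and a constant independent of $n$, which holds at every temperature. Thus the Langevin dynamics of the gas always equilibrates on the microscopic time scale, in the sense of relative entropy per particle.
\end{abstract}
\maketitle

\section{Introduction}
Let $a_0,\dots,a_n$ be independent standard complex Gaussians and let
\[
f_n(z)=\sum_{j=0}^n a_j\sqrt{\tbinom nj}\,z^j .
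\]
Projecting the roots of $f_n$ stereographically gives $n$ random points on the unit sphere $\bS^2$. We list them in uniformly random order and call them the \emph{elliptic zeros}. This paper is about what happens when they are used as the starting point of a descent method.

\subsection{Logarithmic energy}
Put
\[
\cE_n(x_1,\dots,x_n)=-\sum_{i\ne j}\log|x_i-x_j| .
\]
Smale's Seventh Problem \cite{Smale} is to find, in polynomial time, points of $\bS^2$ whose energy is within $O(\log n)$ of the minimum. By \cite{BS},
\begin{equation}\label{eq:min}
\min\cE_n=\big(\tfrac12-\log2\big)n^2-\tfrac12n\log n+C_{\sf min}\,n+o(n).
\end{equation}
The recent preprint \cite{OAI} shows that $C_{\sf min}=-0.0556\ldots$, the value given by the triangular lattice; see also \cite{MS}. We will not need this value.

Armentano, Beltr\'an and Shub \cite{ABS} showed that the elliptic zeros have mean energy
\begin{equation}\label{eq:abs}
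\big(\tfrac12-\log2\big)n^2-\tfrac12n\log n+\big(\log 2-\tfrac12\big)n ,
\end{equation}
and Michelen and Yakir \cite{MY} proved that the fluctuations are Gaussian and of order $\sqrt n$. So the zeros miss the minimum by about $0.249\,n$. Both papers suggest closing this gap by gradient descent. The difficulty, noted in \cite{MY}, is that $\cE_n$ seems to have exponentially many local minima.

\subsection{Main results}
For $\beta>0$ consider the gradient flow with noise
\begin{equation}\label{eq:flow}
{\rm d}x_i=-\frac{2\pi}{n}\nabla_i\cE_n\dd t+\sqrt{\frac{8\pi}{\beta n}}\dd B_i ,
\end{equation}
where the $B_i$ are independent Brownian motions on $\bS^2$. The time scale is microscopic: in unit time the noise moves a point by about $(\beta n)^{-1/2}$. We write $X_t$ for the configuration at time $t$.

\begin{theorem}\label{thm:main}
There are absolute constants $A,\eps_0>0$ with the following property. Let $0<\eps<\eps_0$, and start \eqref{eq:flow} from the elliptic zeros with $\beta=\eps^{-2}$. Then
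\[
\bE\,\cE_n(X_t)\le\min\cE_n+\eps n\qquad\text{for all } n\ge\eps^{-A}\text{ and } t\ge\exp(\eps^{-A}).
\]
\end{theorem}

The flow is reversible for the Coulomb gas $P=P_{n,\beta}$, the law on $(\bS^2)^n$ with density proportional to $e^{-\beta\cE_n/2}$. Let $D(\cdot\|\cdot)$ be the relative entropy. For a law $\nu$ with ${\rm d}\nu=f\dd P$, the Fisher information is
\[
I(\nu)=\frac{4\pi}{n}\int\sum_i|\nabla_i\log f|^2\dd\nu .
\]
It is $+\infty$ unless $\sqrt f$ is locally in $H^1$ on the set $\Omega_n$ of tuples of distinct points. Theorem~\ref{thm:main} comes from the following inequality, which is our main result.

\begin{theorem}\label{thm:lsi}
For every $\beta_0>0$ there is $A=A(\beta_0)$ such that the following holds. Let $\beta\ge\beta_0$, $b=2+\beta$, $0<\eps\le1$ and $n\ge(b/\eps)^A$. Then every exchangeable law $\nu$ on $(\bS^2)^n$ satisfies
\[
D(\nu\|P)\le\eps n+\exp\big((b/\eps)^A\big)\,I(\nu).
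\]
\end{theorem}

\begin{corollary}\label{cor:relax}
In the setting of Theorem~\ref{thm:lsi}, and after increasing $A$, the law $\nu_t$ of $X_t$ satisfies
\[
D(\nu_t\|P)\le\eps n+e^{-t/T}D(\nu_0\|P),\qquad T=\exp\big((b/\eps)^A\big),
\]
for every exchangeable $\nu_0$. For the elliptic zeros, $D(\nu_0\|P)\le Cbn$ with $C$ absolute.
\end{corollary}

Recall that an event of $P$-probability at most $e^{-\delta n}$ has $\nu$-probability at most $(D(\nu\|P)+\log2)/(\delta n)$. So every law of large numbers that holds for the gas with an exponential rate also holds for the flow from the elliptic zeros, as $n\to\infty$ and then $t\to\infty$.

To obtain an algorithm, put $\widetilde\cE_n=-\frac12\sum_{i\neq j}\log(|x_i-x_j|^2+n^{-5})$. In a \emph{step of length $h$}, each $x_i$ first moves for time $h$ along the great circle with initial velocity $-\frac{2\pi}n\nabla_i\widetilde\cE_n$. It then receives an independent spherical Brownian increment of duration $8\pi h/(\beta n)$.

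\begin{theorem}\label{thm:alg}
There is an absolute constant $c>0$ with the following property. Let $\beta=(\log n)^{2c}$ and let $\tau$ be uniform in $[0,n^2]$. Starting from the elliptic zeros, take steps of length $n^{-14}$, shortening the last one so that their total length is $\tau$. With probability tending to one, the output has energy at most $\min\cE_n+n/(\log n)^c$.
\end{theorem}

These results do not solve Smale's problem, since the gap is far larger than $\log n$. They also leave open what the flow does without noise.

\subsection{Related works}
Kabra et al.\ \cite{Kabra} recently gave a linear-time construction with a sublinear energy gap. Our aim is different: to show that the generic method, which knows nothing about the minimizers, also finds the optimal linear term. Beltr\'an and Hardy \cite{BH} showed that a sample of $P_{n,\beta}$ with $\beta$ of order $n$ meets Smale's bound with high probability, which raises the question of sampling the gas at low temperature. The general theory of annealing \cite{HKS} concerns a fixed landscape and gives no bound uniform in $n$.

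The planar analogue of \eqref{eq:flow} was studied for fixed $n$ in \cite{BCF,LM}. Bounds uniform in $n$ are very recent. Chafa\"i \cite{Chafai} and Suzuki \cite{Suzuki} found the sharp Poincar\'e inequality for symmetric functions at $\beta=2$. Rosenzweig \cite{Ros} and Becker and Menegaki \cite{BM} treat mean-field temperatures. In equilibrium, Boursier and Lebl\'e \cite{BL} proved exponential decay of correlations for $\beta\le2$. The gas is expected to freeze when $\beta$ is large, and we know of no earlier relaxation bound in that regime which is uniform in $n$.

For lattice systems with finite range, the decrease of the free energy per site to its minimum goes back to Holley \cite{Holley}. For the log-gas on the line, fast relaxation at all temperatures rests on the convexity of the energy \cite{EY}. Here the interaction has infinite range and the energy is not convex.

\subsection{Outline of the proof}
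Suppose that $I(\nu)/n$ is very small. As in Holley's argument, we show that $\nu$ is nearly in equilibrium inside a large random block, given the points outside. If $\nu$ had more free energy per particle than $P$, then copying a piece of $P$ into the block would lower the free energy, which is a contradiction. Three difficulties are specific to the Coulomb gas.

\subsubsection{Concentration of energy}
The excess energy might sit in rare holes or clumps much larger than the block. Small forces do not exclude this, since $n$ equally spaced points on the equator feel no force at all. We attach a radius $r_i$ to each point, in the manner of Fefferman and Phong \cite{Fef}. A pointwise Hardy inequality of the type in \cite{Haj} bounds $\sum r_i^{-2}$ by the Fisher information. It uses that the Laplacian of $\cE_n$ is constant, a fact exploited earlier by Beltr\'an \cite{Beltran}. We then prove that the field is controlled everywhere by its values on the charges (Lemma~\ref{lem:field}). The device used there, minimizing over measures and applying the maximum principle to the first variation, is borrowed from Eiderman, Nazarov and Volberg \cite{ENV}.

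\subsubsection{Long range}
An integration by parts with the stress tensor shows that the field carries little energy at long wavelengths. This reduces us to an interaction of large but finite range.

\subsubsection{Neutrality}
Changing a block must not create a large charge near its boundary. In place of the screening construction of \cite{SS,AS}, we use blocks with a soft boundary, defined by random thinning.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} states four propositions and deduces Theorem~\ref{thm:lsi} from them. They are proved in Sections~\ref{sec:local}--\ref{sec:replace}. Section~\ref{sec:dyn} treats the flow. The appendices contain an entropy bound for the elliptic zeros and the discretization.

\subsection*{Notation}
We write $\mu$ for the uniform probability measure on the sphere, $\TV$ for the total variation distance and $|x-y|$ for the chordal distance. A configuration $X$ is identified with $\sum\delta_{x_i}$. Constants $c,C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $\beta_0$. Throughout, $b=2+\beta$ and $n$ is larger than an absolute constant.

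\section{Preliminaries}\label{sec:prelim}

\subsection{Rescaling}
From now on we work on the sphere $S$ of area $n$ and radius $R=\sqrt{n/4\pi}$, with area measure $m$. The cap $B(x,a)=\{y\in S:|x-y|<a\}$ has area $\pi a^2$. Let $g(x,y)=-\log|x-y|+c_n$, normalized to have mean zero in each variable. Then
\[
-\Delta_xg(x,y)=2\pi(\delta_y-1/n).
\]
We write $g\sigma$ for the potential of a measure $\sigma$, and $H(X)=\sum_{i<j}g(x_i,x_j)$. Up to an additive constant, $H=\cE_n/2$. In these units ${\rm d}P=Z^{-1}e^{-\beta H}\dd\mu^n$ and $I(\nu)=\int|\nabla\log f|^2\dd\nu$, and the flow has generator $\beta^{-1}\Delta-\nabla H\cdot\nabla$.

We use two elementary facts. The first is Newton's theorem: if $\sigma$ is a probability measure on $B(x,a)$, radial about $x$, and $a\le R$, then
\begin{equation}\label{eq:newton}
g(\cdot,x)-g\sigma=e+\text{const},\qquad 0\le e(z)\lesssim\log_+\frac a{|z-x|}.
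\end{equation}
The second is that every unit tangent vector extends to an infinitesimal rotation $K$ with $|K|\le1$. We call such $K$ a \emph{rotation field}. As a differential operator, $K$ is skew-adjoint and commutes with $\Delta$ and with all radial convolutions.

Call $\nu$ \emph{smooth} if ${\rm d}\nu=\varphi^2\dd P$ with $\varphi\in C_c^\infty(\Omega_n)$ symmetric. Cutting off at distance $\delta$ from the diagonals costs $O_{n,\beta}(\delta^\beta)$ in Dirichlet energy, so $C_c^\infty(\Omega_n)$ is dense in $H^1(P)$. Since relative entropy is lower semicontinuous, it suffices to prove Theorem~\ref{thm:lsi} for smooth $\nu$.

Fix such a $\nu$. Write $\iota=I(\nu)/n$, and write $\psi^2$ for its density with respect to $m^n$, where $\psi\in C_c^\infty(\Omega_n)$. Integrating by parts,
\begin{equation}\label{eq:fisher}
I(\nu)=4\int\Big|\nabla\psi+\frac\beta2\psi\nabla H\Big|^2=\int\Big(4|\nabla\psi|^2+\beta^2|\nabla H|^2\psi^2-2\beta\psi^2\Delta H\Big).
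\end{equation}
Since $\Delta H\le2\pi n$, the Fisher information relative to $\mu^n$ satisfies
\begin{equation}\label{eq:J}
J(\nu):=4\int|\nabla\psi|^2\le(\iota+4\pi\beta)n .
\end{equation}
Below, $X$ has law $\nu$ and $y$ is an independent uniform point of $S$.

\subsection{The local energy}
Let $U_i=\sum_{j\ne i}g(\cdot,x_j)$ and
\[
r_i=\sup\Big\{r\in(0,1]:\ |\nabla U_i|\le1/r\text{ on }B(x_i,r)\Big\}.
\]
Then $r_i\le|x_i-x_j|$ for $j\ne i$, so the caps $B(x_i,r_i/4)$ are disjoint. Let $\rho_i$ be the uniform probability density on the $i$th cap, and put $\rho=\sum\rho_i$ and $u=g\rho$. Then $\Delta u=2\pi(1-\rho)$. By Newton's theorem,
\begin{equation}\label{eq:oncap}
\nabla u=\nabla g\rho_i+\nabla U_i\quad\text{and}\quad|\nabla u|\lesssim1/r_i\qquad\text{on }B(x_i,r_i/4).
\end{equation}
The \emph{local energy} is the measure
\[
W=(1+|\nabla u|^2)\,m+\sum_ir_i^{-2}\delta_{x_i}.
\]
If $a$ is a function supported in a set $E$ and $a^*(x)=\sup_{B(x,1)}|a|$, then Cauchy--Schwarz and the disjointness of the caps give
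\begin{equation}\label{eq:count}
\int|a|\dd(X+m)\lesssim W(E)^{1/2}\|a^*\|_2 .
\end{equation}
In particular $X(B(y,L))\lesssim L\,W(B(y,L))^{1/2}$ for $L\ge1$.

In the same way, if $k$ points with $r_i<t$ lie in a cap of radius $2t$, then $k^2\lesssim t^2\sum r_i^{-2}$, the sum being over those points. Hence $E$ contains $O(t^2W(E))$ pairs at distance less than $t$. Integrating in $t$,
\begin{equation}\label{eq:pairs}
\sum_{i\ne j:\ x_i,x_j\in E}\log_+\frac2{|x_i-x_j|}\lesssim W(E).
\end{equation}

\begin{proposition}\label{prop:local}
We have $\bE W(S)\lesssim(\iota+b^2)n$. Moreover, there is $\gamma=\gamma(\beta_0)\in(0,1]$ such that for $1\le a\le R$, $\la\ge1$ and every event $\cA$,
\[
\bE\big[W(B(y,a))\one_\cA\big]\lesssim a^2\big(\la^4\,\bP(\cA)+\iota+b^2\la^{-\gamma}\big).
\]
\end{proposition}

\subsection{Splitting the energy}
Let $1\le\ell\le R/10$. Let $M$ be the averaging operator with kernel $k(x,z)=\ell^{-2}k_0(|x-z|^2/\ell^2)$. Here $k_0\ge0$ is a fixed smooth function vanishing on $[1,\infty)$, normalized so that $M1=1$. Let $g^>$ be the kernel of $MgM$. By \eqref{eq:newton}, $g=g^>+g^<+\text{const}$ with $0\le g^<(x,z)\lesssim\log_+(2\ell/|x-z|)$. Therefore
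\[
H=H^<+H^>+\text{const},\qquad H^<(X)=\sum_{i<j}g^<(x_i,x_j),\qquad H^>(X)=\frac12\iint g^>\dd X\dd X .
\]
With $V=gMX$ we have $H^>(X)=\frac1{4\pi}\int|\nabla V|^2$. For any signed measure $q$,
\begin{equation}\label{eq:quad}
H^>(X+q)=H^>(X)+\int MV\dd q+H^>(q).
\end{equation}

By \eqref{eq:newton}, $V=Mu+M\sum e_i+\text{const}$, where $e_i$ is supported on the $i$th cap and $\|e_i\|_1\lesssim r_i^2$. The caps are disjoint and $|\nabla k|\lesssim\ell^{-3}$. So for every rotation field $K$ and every $z\in S$,
\begin{equation}\label{eq:V}
KV(z)=\int k(x,z)Ku(x)\dd m(x)+O(1/\ell),\qquad|\nabla V(z)|^2\lesssim\ell^{-2}W(B(z,\ell)).
\end{equation}

\begin{proposition}\label{prop:long}
If $\iota\le\ell^{-2}$, then $\bE|\nabla V(y)|^2\lesssim\theta$, where $\theta=b^2\ell^{-\gamma/12}$.
\end{proposition}

\subsection{Blocks}
Give each point an independent uniform mark in $[0,1]$. For $16\le L\le R/10$ put $w=L^{3/4}$ and
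\[
\chi(x)=\min\Big\{1,\frac{(L-|x-y|)_+}w\Big\},\qquad\La=\{(x,t)\in S\times[0,1]:t<\chi(x)\}.
\]
The volume $|\La|=\int\chi\dd m$ is of order $L^2$, and we set $p=|\La|/n$. The azimuthal equal-area chart at $y$ is bi-Lipschitz on $B(y,2L)$, with absolute constants. In this chart $\La$ is a truncated cone, so it is convex. We abbreviate $W_0=W(B(y,2L))$.

Points in $\La$ are called \emph{free} and the others \emph{frozen}. Let $\cF$ be generated by $y$ and the frozen marked points. The number $N$ of free points is $\cF$-measurable. Given $\cF$, the free points in random order have a law $\nu_\La$ on $\La^N$ with density proportional to $\psi^2$. Let $\mu_\La$ be the uniform law on $\La^N$, and $P_\La$ the law with density proportional to $e^{-\beta H}$. Let $I_\La$ and $J_\La$ be the Fisher informations of $\nu_\La$ relative to $P_\La$ and $\mu_\La$. Each point is free with probability $p$ given $X$, so
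\begin{equation}\label{eq:IJ}
\bE I_\La=p\,I(\nu),\qquad\bE J_\La=p\,J(\nu).
\end{equation}

Let $\Pi$ be the Poisson process of unit intensity on $S\times[0,1]$. Viewing $\nu$ as a marked point process, we have $D(\nu\|\Pi)=D(\nu\|\mu^n)+a_n$, where $a_n\ge0$ depends only on $n$. For $E\subset S\times[0,1]$, let $D_E(\nu)$ be the relative entropy of the restrictions of $\nu$ and $\Pi$ to $E$.

\begin{lemma}\label{lem:entropy}
The following hold.
\begin{enumerate}
\item[(a)] $\bE D_\La(\nu)\le p\,D(\nu\|\Pi)$.
\item[(b)] $\bE D(\nu_\La\|\mu_\La)\ge p\,D(\nu\|\Pi)-CL(\iota+b^2)$.
\item[(c)] $D(\nu_\La\|\mu_\La)\le D(\alpha\|\mu_\La)+CL\big(N\TV(\nu_\La,\alpha)J_\La\big)^{1/2}$ for every law $\alpha$ on $\La^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Shearer's inequality \cite{CGFS}. Since $\Pi$ is independent on disjoint sets, $E\mapsto D_E(\nu)$ is increasing and supermodular. So $\sum_jD_{E_j}(\nu)\le s\,D(\nu\|\Pi)$ whenever no point lies in more than $s$ of the sets $E_j$.

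Shift the marks of $\La$ by a uniform amount modulo one. This does not change $D_\La$ or $D_{\La^c}$, and it makes $\La$ cover each point with probability exactly $p$. Taking many independent copies and using the uniform law of large numbers, we get (a), and also $\bE D_{\La^c}(\nu)\le(1-p)D(\nu\|\Pi)$. By the chain rule, the latter says that
\[
\bE\Big[D(\nu_\La\|\mu_\La)+\log\frac{N!\,e^{|\La|}}{|\La|^N}\Big]\ge p\,D(\nu\|\Pi).
\]
By Stirling's formula, the logarithm is at most $(N-|\La|)^2/|\La|+1+\log(N+1)$. We have $\bE N=|\La|$ and $\bE(N-\int\chi\dd X)^2\le|\La|$. Replacing $X$ by $\rho$ and integrating by parts,
\[
\Big|\int\chi\dd(X-m)\Big|\lesssim\frac{X(B(y,2L))}w+\int|\nabla\chi||\nabla u|\lesssim\frac LwW_0^{1/2}.
\]
Since $\bE W_0\lesssim L^2(\iota+b^2)$ by Proposition~\ref{prop:local}, (b) follows.

For (c), the entropy is displacement convex on a convex Euclidean domain. This gives the HWI inequality \cite{OV}, \cite[\S10.4]{AGS}: the difference of the two entropies is at most the quadratic Wasserstein distance times the square root of the Fisher information. Apply it in the chart, where the squared distance is $O(NL^2\TV(\nu_\La,\alpha))$.
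\end{proof}

\begin{proposition}\label{prop:equil}
There is $A_1=A_1(\beta_0)$ such that if $\iota\le\exp(-(bL)^{A_1})$, then $\bE D(\nu_\La\|P_\La)\le1$.
\end{proposition}

\begin{proposition}\label{prop:replace}
Let $\ell\ge2$ and $L=\ell^{20}\le R/10$. Let $\nu,\nu'$ be smooth laws with Fisher information at most $n\ell^{-2}$, with $\nu'$ rotation invariant, and let $Y$ have law $\nu'$. Then the free points of $X$ can be replaced by $N$ random points of $\La$ so that their conditional law $\alpha$ given $\cF$ and the new configuration $X'$ satisfy
\[
D(\alpha\|\mu_\La)\le D_\La(\nu'),\qquad\bE[H(X')-H(X)]\le p\,\bE[H(Y)-H(X)]+C\theta L^2\log^2L .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lsi}]
We begin with a crude bound. Take $L=16$ and $\alpha=\mu_\La$ in Lemma~\ref{lem:entropy}(b),(c). With \eqref{eq:J} and \eqref{eq:IJ}, this gives $D(\nu\|\mu^n)\lesssim(\iota+b^2)n$. With $\ell=1$, the bounds \eqref{eq:pairs} and \eqref{eq:V} give $H-\min H\le H^<+H^>\lesssim W(S)$. Since $Z\le e^{-\beta\min H}$,
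\begin{equation}\label{eq:crude}
D(\nu\|P)=D(\nu\|\mu^n)+\beta\,\bE H+\log Z\lesssim b(\iota+b^2)n .
\end{equation}

Now let $\ell=(b/\eps)^{A_2}$ with $A_2$ large, and let $L=\ell^{20}$. If $A$ is large, then $L\le R/10$. Let $\iota_0$ be the smaller of $\ell^{-2}$ and $\exp(-(bL)^{A_1})$. If $\iota>\iota_0$, then \eqref{eq:crude} gives $D(\nu\|P)\lesssim b^3\iota_0^{-1}I(\nu)$, which suffices.

Suppose that $\iota\le\iota_0$. By cutting off $P$ near the diagonals, choose a smooth rotation invariant $\nu'$ with $I(\nu')$ and $D(\nu'\|P)$ as small as we like. Take $\alpha$ and $X'$ from Proposition~\ref{prop:replace}. The inequality $D(\alpha\|P_\La)\ge0$ can be written as
\[
D(\nu_\La\|\mu_\La)\le D(\nu_\La\|P_\La)+D(\alpha\|\mu_\La)+\beta\,\bE[H(X')-H(X)\mid\cF].
\]
Take expectations. Use Lemma~\ref{lem:entropy}(b) for $\nu$, Lemma~\ref{lem:entropy}(a) for $\nu'$, and Propositions~\ref{prop:equil} and~\ref{prop:replace}. We obtain
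\[
p\Big(D(\nu\|\Pi)-D(\nu'\|\Pi)+\beta\,\bE[H(X)-H(Y)]\Big)\lesssim b^2L+b\,\theta L^2\log^2L .
\]
The bracket equals $D(\nu\|P)-D(\nu'\|P)$, and $p\gtrsim L^2/n$. Hence $D(\nu\|P)\lesssim nb^3\ell^{-\gamma/12}\log^2\ell$. This gives $D(\nu\|P)\le\eps n$ when $A_2$ is large.
\end{proof}

\section{Local bounds on the energy. Proof of Proposition~\ref{prop:local}}\label{sec:local}

\subsection{A Hardy inequality}
Fix $n-1$ distinct charges and let $U$ be their potential. For $x\in S$ let $r(x)$ be the supremum of those $r\le1$ for which $|\nabla U|\le1/r$ on $B(x,r)$. By inclusion of caps, the function $r$ is $1$-Lipschitz.

\begin{lemma}\label{lem:hardy}
If $\phi$ is Lipschitz on $S$ and vanishes near the charges, then
\[
\|\phi/r\|_2\lesssim\|\nabla\phi\|_2+\|\phi\nabla U\|_2+\|\phi\|_2 .
\]
\end{lemma}

\begin{proof}
Let $x$ be a point with $0<r=r(x)\le1/10$. By definition there is $z\in B(x,2r)$, not a charge, with $|\nabla U(z)|\ge1/(2r)$. Let $C_t=\partial B(z,t)$ for $r<t<2r$. We claim that the average of $|\nabla U|$ over $C_t$ is at least $1/(4r)$ for almost every such $t$.

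If $B(z,t)$ contains a charge, the flux of $\nabla U$ through $C_t$ is at most $2\pi^2t^2-2\pi\le-\pi$, and the claim follows. Otherwise $\Delta U$ is constant in $B(z,t)$. Take a rotation field with $KU(z)=|\nabla U(z)|$. Then $KU$ is harmonic in $B(z,t)$, and the claim follows from the mean value property.

Put $G=|\nabla\phi|+|\phi\nabla U|$. The claim gives $\min_{C_t}|\phi|\lesssim\int_{C_t}|\phi\nabla U|$, and therefore $\max_{C_t}|\phi|\lesssim\int_{C_t}G$. Averaging in $t$, the mean of $|\phi|$ over the annulus is $O(r\,\mathcal MG(x))$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. The annulus fills a fixed proportion of $B(x,4r)$, and the mean of $|\phi-\phi(x)|$ over $B(x,4r)$ is $O(r\,\mathcal M|\nabla\phi|(x))$. Hence
\[
|\phi(x)|/r(x)\lesssim\mathcal MG(x).
\]
Where $r>1/10$ we have $|\phi|/r\le10|\phi|$. The maximal theorem finishes the proof.
\end{proof}

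\begin{lemma}\label{lem:radii}
There is $\gamma\in(0,1]$ such that for all $\la\ge1$,
\[
\bE\sum_ir_i^{-2}\one\{r_i\le1/\la\}\lesssim(\iota+b^2\la^{-\gamma})n .
\]
\end{lemma}

\begin{proof}
Let $Q(\phi)=\int|\nabla\phi+\frac\beta2\phi\nabla U|^2$. Expanding as in \eqref{eq:fisher} and using Lemma~\ref{lem:hardy},
\[
\|\phi/r\|_2^2\le C_0\big(Q(\phi)+b\|\phi\|_2^2\big).
\]
Apply this to $h\phi$, where $h=\min\{1,(\la r)^{-\gamma/2}\}$. Since $|\nabla h|\le\gamma h/(2r)$, we have $Q(h\phi)\le2Q(\phi)+\frac12\gamma^2\|h\phi/r\|_2^2$. If $C_0\gamma^2\le1$, it follows that
\[
\|h\phi/r\|_2^2\le4C_0Q(\phi)+2C_0b\|h\phi\|_2^2 .
\]
The part of the last term coming from $\{r^2\le1/(4C_0b)\}$ can be absorbed on the left. Elsewhere $h^2\lesssim b\la^{-\gamma}$. Thus
\[
\int_{\{r\le1/\la\}}\phi^2/r^2\lesssim Q(\phi)+b^2\la^{-\gamma}\|\phi\|_2^2 .
\]
Take $\phi=\psi$ as a function of $x_i$, integrate over the other variables, sum over $i$, and use \eqref{eq:fisher}.
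\end{proof}

\subsection{The field is controlled on the charges}

\begin{lemma}\label{lem:field}
Let $\rho\ge0$ be bounded with $\int\rho\dd m=n$, and let $\Delta v=1-\rho$. For every $\la>0$,
\[
\int_{\{|\nabla v|\ge4\la\}}|\nabla v|^2\dd m\le C\int_{\{|\nabla v|>\la\}}\rho\,|\nabla v|^2\dd m ,
\]
with $C$ absolute.
\end{lemma}

\begin{proof}
Fix a smooth, radial, convex function $F_0\ge0$ on $\mathbb R^2$ which vanishes on the unit disc and satisfies $\nabla F_0(\xi)=\xi$ for $|\xi|\ge2$. Put $F(\xi)=\la^2F_0(\xi/\la)$ and $G(\xi)=4F(\xi/2)$. Then $G$ vanishes for $|\xi|\le2\la$. For $|\xi|\ge2\la$ we have $D^2F={\rm Id}$, $|D^2G|\lesssim1$ and $G\lesssim F$. Also $F\lesssim|\xi|^2\one\{|\xi|>\la\}$, while $G\gtrsim|\xi|^2$ for $|\xi|\ge4\la$. So it suffices to show that, for a small absolute $\eta>0$,
\[
\mathcal J(\rho)=\int\big(\rho F(\nabla v)-\eta\,G(\nabla v)\big)\dd m\ge0 .
\]

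Fix $\kappa>1$, and consider all densities with $0\le\rho\le\kappa$ and $\int\rho=n$. This class is weak-$*$ compact, and weak-$*$ convergence of $\rho$ implies uniform convergence of $\nabla v$. Hence $\mathcal J$ has a minimizer, and we may assume that $\rho$ is one. The first variation of $\mathcal J$ is the continuous function
\[
\Phi=F(\nabla v)+\zeta,\qquad\text{where}\quad\Delta\zeta=\div\big(\rho\,DF(\nabla v)-\eta\,DG(\nabla v)\big).
\]
Since $\rho$ minimizes $\int\Phi\rho$ in the class, there is a constant $c_0$ such that, almost everywhere,
\begin{equation}\label{eq:bathtub}
\rho=0\ \text{ on }\{\Phi>c_0\},\qquad\rho=\kappa\ \text{ on }\{\Phi<c_0\}.
\end{equation}

Write $\mathsf H=\nabla^2v$. For smooth $\rho$, Bochner's formula gives
\[
\Delta F(\nabla v)=\tr(D^2F\,\mathsf H^2)-DF\cdot\nabla\rho+R^{-2}DF\cdot\nabla v .
\]
The term containing $\nabla\rho$ cancels against a term of $\Delta\zeta$, and so
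\begin{equation}\label{eq:DeltaPhi}
\Delta\Phi=\tr\big(D^2F\,(\mathsf H^2+\rho\mathsf H)\big)-\eta\tr(D^2G\,\mathsf H)+R^{-2}DF\cdot\nabla v .
\end{equation}
By approximation in $L^s$ and the Calder\'on--Zygmund estimates, \eqref{eq:DeltaPhi} holds for bounded $\rho$, and $\Phi\in W^{2,s}$ for all $s<\infty$. The last term of \eqref{eq:DeltaPhi} is nonnegative. We distinguish two cases.
\begin{enumerate}
\item[(i)] Where $|\nabla v|<2\la$ and $\rho=0$, convexity of $F$ gives $\Delta\Phi\ge0$.
\item[(ii)] Where $|\nabla v|\ge2\la$ and $\rho\le1/2$, we have $\tr\mathsf H=1-\rho\ge1/2$, so $|\mathsf H|\ge1/3$. Then $\Delta\Phi\ge|\mathsf H|^2-C\eta|\mathsf H|>0$ if $\eta$ is small.
\end{enumerate}

By \eqref{eq:bathtub}, the open set $\{\Phi>c_0\}$ is not all of $S$, and by (i) and (ii) $\Phi$ is subharmonic on it. By the maximum principle this set is empty. Hence $\Phi=c_0$ almost everywhere on $\{\rho<\kappa\}$. Since $\Delta\Phi=0$ almost everywhere on a level set of $\Phi$, case (ii) occurs only on a null set. Thus $\rho>1/2$ almost everywhere on $\{|\nabla v|\ge2\la\}$, and $\mathcal J(\rho)\ge0$ for small $\eta$. As $\kappa$ was arbitrary, the lemma follows.
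\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Apply Lemma~\ref{lem:field} to $v=u/2\pi$ and use \eqref{eq:oncap}. For a suitable absolute $C_1$,
\[
\int_{\{|\nabla u|>C_1\la\}}|\nabla u|^2\lesssim\sum_ir_i^{-2}\one\{r_i\le1/\la\}.
\]
Let $W^\la$ consist of $|\nabla u|^2m$ restricted to $\{|\nabla u|>C_1\la\}$, together with the atoms of $W$ that have $r_i\le1/\la$. By Lemma~\ref{lem:radii}, $\bE W^\la(S)\lesssim(\iota+b^2\la^{-\gamma})n$. Taking $\la=1$ gives the first assertion.

A cap of radius $a\ge1$ contains $O(\la^2a^2)$ points with $r_i>1/\la$. Hence $(W-W^\la)(B(y,a))\lesssim\la^4a^2$ always. Since $\bE W^\la(B(y,a))=\pi a^2\,\bE W^\la(S)/n$, the second assertion follows.
\end{proof}

\section{The long-range field. Proof of Proposition~\ref{prop:long}}
Fix $z\in S$ and a rotation field $K$. Put $T=KV(z)$ and $\xi=k(\cdot,z)K$. We first compare $T$ with the forces acting on the points near $z$.

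The stress tensor identity reads
\[
\int(\xi\cdot\nabla u)\Delta u=\int\Big(\tfrac12|\nabla u|^2\div\xi-\nabla\xi(\nabla u,\nabla u)\Big).
\]
The symmetric part of $\nabla K$ vanishes, so the right side is $O(\ell^{-3}W(B(z,\ell)))$. Since $1=\rho+\Delta u/2\pi$, \eqref{eq:V} gives
\[
T=\int\rho\,\xi\cdot\nabla u+O\big(\ell^{-3}W(B(z,\ell))\big).
\]
By \eqref{eq:oncap}, replacing $k(\cdot,z)$ by $k(x_i,z)$ on the $i$th cap changes the integral by $O(\ell^{-3})$. There is no change unless $x_i\in B(z,2\ell)$. Next, $\int\rho_iKg\rho_i=0$ by skew-adjointness, and $\int\rho_iKU_i=KU_i(x_i)$ because $KU_i$ is harmonic on the cap. Therefore
\begin{equation}\label{eq:T}
T=\sum_i\xi(x_i)\cdot\nabla_iH+O\big(\ell^{-3}W(B(z,2\ell))\big).
\end{equation}

Let $s(t)=t/\sqrt{1+t^2}$, and let $\Xi$ be the vector field on $S^n$ with components $s(T)\xi(x_i)$. Integration by parts gives
\[
\beta\,\bE[\Xi\cdot\nabla H]=\bE[\div\Xi+\Xi\cdot\nabla\log f].
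\]
We have $|\nabla_iT|\lesssim\ell^{-3}\int_{B(z,\ell)}|x-x_i|^{-1}\dd m(x)\lesssim\ell^{-2}$. Hence $|\div\Xi|\lesssim\ell^{-3}X(B(z,\ell))$. Multiplying \eqref{eq:T} by $s(T)$, we find
\[
\bE[Ts(T)]\lesssim\ell^{-3}\,\bE W(B(z,2\ell))+\bE\sum_ik(x_i,z)|\nabla_i\log f| .
\]
Use this for two orthogonal directions at $z$, and average over $z$. By Proposition~\ref{prop:local} and Cauchy--Schwarz,
\[
\bE\min\{1,|\nabla V(y)|^2\}\lesssim b^2/\ell+\sqrt\iota\lesssim b^2/\ell .
\]

Let $\la=\ell^{1/12}$ and $\cA=\{|\nabla V(y)|>1/\la\}$, so that $\bP(\cA)\lesssim b^2\la^2/\ell$. By \eqref{eq:V} and Proposition~\ref{prop:local},
\[
\bE|\nabla V(y)|^2\lesssim\la^{-2}+b^2\la^6/\ell+\iota+b^2\la^{-\gamma}\lesssim\theta .
\]
This proves Proposition~\ref{prop:long}.\qed

\section{Local equilibrium. Proof of Proposition~\ref{prop:equil}}
In this section we split the energy with $\ell=1$. Let $\Sigma\ge0$ be the sum of $g^<$ over the pairs with at least one free member.

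\begin{claim}\label{claim:osc}
Let $X'$ be obtained from $X$ by moving the free points within $\La$. With $W_0$ computed for $X$,
\[
|H(X')-H(X)-\Sigma(X')|\lesssim L^3W_0 .
\]
\end{claim}

\begin{proof}
The change in $H^<$ is $\Sigma(X')-\Sigma(X)$, and $\Sigma(X)\lesssim W_0$ by \eqref{eq:pairs}. The measure $q=X'-X$ has total mass zero, is supported in $B(y,L)$, and has total variation at most $2N\lesssim LW_0^{1/2}$. On $B(y,L)$ we have $|\nabla MV|\lesssim W_0^{1/2}$ by \eqref{eq:V}, so $|\int MV\dd q|\lesssim L^2W_0$. Since $|\nabla g^>|\lesssim1$, we also have $0\le H^>(q)\lesssim LN^2\lesssim L^3W_0$. Now apply \eqref{eq:quad}.
\end{proof}

Let $\Theta=(bL)^{A_1/9}$ with $A_1$ large, so that $\iota\le\exp(-\Theta^9)$.

\begin{claim}\label{claim:tv}
We have $\bE\TV(\nu_\La,P_\La)\lesssim b^2L^2/\Theta$.
\end{claim}

\begin{proof}
By Markov's inequality, $\bP(W_0>\Theta)\lesssim b^2L^2/\Theta$. We may therefore restrict to frozen configurations for which $\bP(W_0\le\Theta\mid\cF)>0$. Then $B(y,2L)$ contains at most $\Theta$ points, and Claim~\ref{claim:osc} shows that $H=\text{const}+\Sigma+O(L^3\Theta)$ on all of $\La^N$. Since $\int\Sigma\dd\mu_\La\lesssim\Theta^2$, Jensen's inequality gives
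\begin{equation}\label{eq:dens}
\exp(-\Theta^3-\beta\Sigma)\le\frac{{\rm d}P_\La}{{\rm d}\mu_\La}\le\exp(\Theta^3).
\end{equation}

Let $\delta=\exp(-\Theta^4)$. Let $\mathcal G_\delta\subset\La^N$ be the set where every free point is at distance at least $\delta$ from all other points. Let $\mathcal B$ be the set of pairs $(\mathbf z,\mathbf z')\in\La^N\times\La^N$ for which the segment joining them in the chart leaves $\mathcal G_\delta$. Put $\phi=({\rm d}\nu_\La/{\rm d}P_\La)^{1/2}$. By the symmetry of $\mathcal B$ and Cauchy--Schwarz,
\begin{align*}
\TV(\nu_\La,P_\La)&\le\frac12\iint|\phi(\mathbf z)^2-\phi(\mathbf z')^2|\dd P_\La\dd P_\La\\
&\le(\nu_\La\otimes P_\La)(\mathcal B)+\Big(\iint_{\mathcal B^c}|\phi(\mathbf z)-\phi(\mathbf z')|^2\dd P_\La\dd P_\La\Big)^{1/2}.
\end{align*}

To bound the last integral, use the upper bound in \eqref{eq:dens} and integrate $\nabla\phi$ along the segment. Then change variables from the nearer endpoint to the moving point, which costs a factor at most $2^{3N}$. The result is at most
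\[
CNL^2\,8^N\exp(2\Theta^3)\int_{\mathcal G_\delta}|\nabla\phi|^2\dd\mu_\La\le\exp(\Theta^8)\,I_\La ,
\]
where we used the lower bound in \eqref{eq:dens} and $\Sigma\lesssim\Theta^6$ on $\mathcal G_\delta$. By \eqref{eq:IJ}, the square root of this has expectation at most $1/\Theta$.

To bound the term with $\mathcal B$, fix $\mathbf z\in\mathcal G_{\sqrt\delta}$ and let $\mathbf z'$ be uniform. Consider a free point and any other point in $B(y,2L)$. Their difference in the chart moves along a line, starting at distance $\gtrsim\sqrt\delta$ from the origin. It comes within $O(\delta)$ of the origin only if its direction lies in a given angle of size $O(\sqrt\delta)$. This has probability $O(\sqrt\delta)$. Summing over pairs and using \eqref{eq:dens}, the $P_\La$-measure of those $\mathbf z'$ with $(\mathbf z,\mathbf z')\in\mathcal B$ is $O(\Theta^2\exp(\Theta^3)\sqrt\delta)=O(1/\Theta)$.

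Finally, if the free points of $X$ are not in $\mathcal G_{\sqrt\delta}$, then one of them has $r_i<\sqrt\delta$, and so $W_0>\Theta$. We have already bounded the probability of this event.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:equil}]
Couple $X$ with a configuration $X'$ that has the same frozen points and whose free points have conditional law $P_\La$. Do this so that $\cA=\{X\ne X'\}$ satisfies $\bP(\cA\mid\cF)=\TV(\nu_\La,P_\La)$. We have
\[
D(\nu_\La\|P_\La)=D(\nu_\La\|\mu_\La)-D(P_\La\|\mu_\La)+\beta\,\bE[H(X)-H(X')\mid\cF].
\]
By Claim~\ref{claim:osc}, $H(X)-H(X')\lesssim L^3W_0\one_\cA$. Also $N\le W_0$ and $\bE J_\La\lesssim bL^2$. Lemma~\ref{lem:entropy}(c) and Cauchy--Schwarz now give
\[
\bE D(\nu_\La\|P_\La)\lesssim bL^2\big(\bE[W_0\one_\cA]\big)^{1/2}+bL^3\,\bE[W_0\one_\cA].
\]
By Claim~\ref{claim:tv} and Proposition~\ref{prop:local} with $\la=\Theta^{1/8}$, we have $\bE[W_0\one_\cA]\lesssim b^2L^4\Theta^{-\gamma/8}$. Taking $A_1$ large completes the proof.
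\end{proof}

\section{Replacing a block. Proof of Proposition~\ref{prop:replace}}\label{sec:replace}
Take $Y$, with its own marks, independent of $X$ and $y$. Let $X_\La$ and $Y_\La$ be the free points of $X$ and $Y$, and let $N'$ be the number of points of $Y_\La$. If $N'>N$, delete $N'-N$ randomly chosen points from $Y_\La$. If $N'<N$, add $N-N'$ independent uniform points of $\La$. Put the result in random order and substitute it for $X_\La$. This defines $X'$.

Given $N$ and $N'$, this operation takes the uniform law on $\La^{N'}$ to the uniform law on $\La^N$. By the data processing inequality and convexity, $D(\alpha\|\mu_\La)\le D_\La(\nu')$. It remains to estimate the energy.

\subsection{The block is almost neutral}
Write $B_2=B(y,2L)$. For a measure $\sigma$ on $B(y,L)$ define the Hilbert norm
\[
\|\sigma\|=\sup\Big\{\int M\phi\dd\sigma:\ \int_{B_2}\big(|\nabla\phi|^2+L^{-2}\phi^2\big)\dd m\le1\Big\}.
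\]
For every such $\phi$, the Poincar\'e inequality on dyadic scales gives $|M\phi|\lesssim\log L$ on $B(y,3L/2)$. Thus $\|\delta_x\|\lesssim\log L$. Testing with a constant gives $|\sigma(S)|\lesssim\|\sigma\|$.

\begin{lemma}\label{lem:neutral}
We have $\bE\|X_\La-\chi m\|^2\lesssim\theta L^2$, and likewise for $Y$.
\end{lemma}

\begin{proof}
Let $\mathcal R=\{0<\chi<1\}$, an annulus of area $O(Lw)$. Given $X$ and $y$, the measure $X_\La-\chi X$ is a sum of independent centered terms, one for each point in $\mathcal R$. Hence
\[
\bE\|X_\La-\chi X\|^2\lesssim Lw\log^2L\lesssim\theta L^2 .
\]

It remains to bound $\int\chi M\phi\dd(X-m)$. We first replace $\chi M\phi$ by $M(\chi\phi)$. The difference is
\[
a(x)=\int k(x,z)\big(\chi(z)-\chi(x)\big)\big(\phi(z)-M\phi(x)\big)\dd m(z)+M\phi(x)\,(M\chi-\chi)(x).
\]
By the Poincar\'e inequality, the first term is $O\big(\frac\ell w\|\nabla\phi\|_{L^2(B(x,\ell))}\big)$. The function $M\chi-\chi$ is $O(\ell/w)$ within distance $\ell$ of the two boundary circles of $\mathcal R$. It is $O(\ell^2/(wL))$ on the rest of $\mathcal R$, because $k$ is radial, and it vanishes elsewhere. Therefore
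\[
\|a^*\|_2\lesssim\frac{\ell^2+\ell^{3/2}L^{1/2}}w\log L\lesssim\ell^{-3}\log L .
\]
By \eqref{eq:count}, the replacement costs $O(\ell^{-3}W_0^{1/2}\log L)$.

Next,
\[
\int M(\chi\phi)\dd(X-m)=\frac1{2\pi}\int(\chi\nabla\phi+\phi\nabla\chi)\cdot\nabla V\dd m .
\]
The trace inequality on circles about $y$ gives $\int_{\mathcal R}\phi^2\lesssim Lw$, so $\|\phi\nabla\chi\|_2^2\lesssim L/w$. Altogether,
\[
\|\chi(X-m)\|^2\lesssim\int_{B_2}|\nabla V|^2+\frac Lw\int_{\mathcal R}|\nabla V|^2+\ell^{-6}W_0\log^2L .
\]
By Propositions~\ref{prop:local} and~\ref{prop:long}, each term has expectation $O(\theta L^2)$.
\end{proof}

Put $q=X'-X$. This measure differs from $Y_\La-X_\La$ by $|N-N'|$ point masses, and $|N-N'|\lesssim\|Y_\La-X_\La\|$. So Lemma~\ref{lem:neutral} gives
\begin{equation}\label{eq:q}
\bE(N-N')^2\lesssim\theta L^2,\qquad\bE\|q\|^2\lesssim\theta L^2\log^2L .
\end{equation}

\subsection{The long-range part}
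Since $q$ has total mass zero, the Poincar\'e inequality on $B_2$ gives $|\int M\phi\dd q|\lesssim\|q\|\,\|\nabla\phi\|_{L^2(B_2)}$ for all $\phi$. Taking $\phi=gMq$ shows that $H^>(q)\lesssim\|q\|^2$. Taking $\phi=V$ and using \eqref{eq:quad}, \eqref{eq:q} and Proposition~\ref{prop:long}, we get
\[
\bE[H^>(X')-H^>(X)]\lesssim\theta L^2\log^2L .
\]
Also $p\,\bE H^>(X)\lesssim\theta L^2$ and $H^>(Y)\ge0$. So $H^>$ satisfies the required inequality.

\subsection{The short-range part}
Recall that $g^<\ge0$, that $g^<$ has range $2\ell$, and that $\int g^<(x,\cdot)\dd m\lesssim\ell^2$. A given pair of points of $X$ has a free member with probability at least $p$. Hence the pairs that are removed have expected energy at least $p\,\bE H^<(X)$. The new pairs are of three kinds.
\begin{enumerate}
\item[(i)] Two points of $Y_\La$. Both members of a given pair of $Y$ are free with probability at most $p$. These pairs contribute at most $p\,\bE H^<(Y)$.
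\item[(ii)] A point of $Y_\La$ and a frozen point $x$ of $X$. Such a pair interacts only if $L-w\le|x-y|\le L+2\ell$. Given $X$ and $y$, the process $Y$ has intensity $m$, by rotation invariance. These pairs contribute $O(\ell^2Lw)$.
\item[(iii)] An added point and any other point. Added points have density $O(L^{-2})$, and $X'(B_2)=X(B_2)$. By \eqref{eq:count} and \eqref{eq:q}, these pairs contribute
\[
O\big(\ell^2L^{-2}\,\bE\big[|N-N'|\,X(B_2)\big]\big)=O(b\,\ell^2L\sqrt\theta).
\]
\end{enumerate}
Since $L=\ell^{20}$, the contributions of (ii) and (iii) are $O(\theta L^2)$. So $H^<$ also satisfies the required inequality, and Proposition~\ref{prop:replace} follows.\qed

\section{The flow. Proofs of Corollary~\ref{cor:relax} and Theorem~\ref{thm:main}}\label{sec:dyn}

\begin{proof}[Proof of Corollary~\ref{cor:relax}]
The function $H$ tends to $+\infty$ at the boundary of $\Omega_n$, and the generator applied to $H$ is at most $2\pi n/\beta$. So the points never collide, and the flow is a conservative diffusion on $\Omega_n$, reversible for $P$. It preserves exchangeability and satisfies the entropy dissipation inequality \cite[\S5.2]{BGL}
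\begin{equation}\label{eq:diss}
D(\nu_t\|P)+\frac1\beta\int_s^tI(\nu_{t'})\dd t'\le D(\nu_s\|P),\qquad 0\le s\le t .
\end{equation}
Theorem~\ref{thm:lsi} and Gr\"onwall's lemma give the first assertion.

For the elliptic zeros, $D(\nu_0\|\mu^n)\le Cn$ by Lemma~\ref{lem:zeros} below, and $\bE H-\min H\le Cn$ by \eqref{eq:min} and \eqref{eq:abs}. The identity in \eqref{eq:crude} then gives $D(\nu_0\|P)\le Cbn$.
\end{proof}

\begin{lemma}\label{lem:energy}
For $\beta\ge2$ and every law $\nu$,
\[
\int H\dd\nu\le\min H+\frac{D(\nu\|P)+n\log(C\beta)}\beta .
\]
\end{lemma}

\begin{proof}
The identity in \eqref{eq:crude} gives $\beta\int H\dd\nu\le D(\nu\|P)-\log Z$. It also gives $-\log Z\le\beta\int H\dd\nu_*+D(\nu_*\|\mu^n)$ for every law $\nu_*$.

The points of a minimizer on the unit sphere are at least $2/\sqrt{n-1}$ apart \cite{Dragnev}, so on $S$ they are at least $1/2$ apart. Let $\nu_*$ be obtained by moving each of them, independently, to a uniform point of the cap of radius $\eta=1/(4\sqrt\beta)$ around it, and permuting at random. These caps are disjoint, and $\Delta_xg=2\pi/n$ off the diagonal. Hence $\int H\dd\nu_*\le\min H+Cn\eta^2$, while
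\[
D(\nu_*\|\mu^n)=\log\frac{n^n}{n!\,(\pi\eta^2)^n}\le n\log(C\beta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Corollary~\ref{cor:relax} with $\beta_0=2$ and defect $n$. For a suitable absolute $A$, it gives $D(\nu_t\|P)\le2n$ whenever $n\ge\eps^{-A}$ and $t\ge\exp(\eps^{-A})$. By Lemma~\ref{lem:energy},
\[
\bE\,\cE_n(X_t)-\min\cE_n\le Cn\eps^2\log(1/\eps),
\]
which is at most $\eps n$ for small $\eps$.
\end{proof}

\appendix

\section{The entropy of the elliptic zeros}

\begin{lemma}\label{lem:zeros}
The density of the elliptic zeros with respect to $\mu^n$ is at most $e^{Cn}$.
\end{lemma}

\begin{proof}
We work on the unit sphere. The joint density is classical \cite{Hannay}, and we recall how it is computed. Write $f_n=a_n\prod(z-\zeta_i)$. The map from $(a_n,\zeta_1,\dots,\zeta_n)$ to the coefficients of $f_n$ is $n!$-to-one, with real Jacobian $|a_n|^{2n}\prod_{i<j}|\zeta_i-\zeta_j|^2$. Also
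\[
\sum|a_j|^2=(n+1)\int|f_n(z)|^2(1+|z|^2)^{-n}\dd\mu .
\]
Integrating out $a_n$ and passing to the sphere, the density is
\[
\prod_{j=0}^n\binom nj^{-1}\ \prod_{i<j}\frac{|x_i-x_j|^2}4\ \Big((n+1)\int\prod_i\frac{|x-x_i|^2}4\dd\mu(x)\Big)^{-(n+1)} .
\]
Since $\int\log(|x-x_i|^2/4)\dd\mu(x)=-1$, Jensen's inequality shows that the last integral is at least $e^{-n}$. By Stirling's formula, $\sum_j\log\binom nj=\frac12n^2-\frac12n\log n+O(n)$. So the logarithm of the density is at most
\[
-\cE_n+\big(\tfrac12-\log2\big)n^2-\tfrac12n\log n+O(n),
\]
which is at most $Cn$ by \eqref{eq:min}.
\end{proof}

\section{Discretization. Proof of Theorem~\ref{thm:alg}}
On $S$, the regularized energy corresponds to
\[
\widetilde H=H-\frac12\sum_{i<j}\log\Big(1+\frac{\delta^2}{d_{ij}^2}\Big),\qquad d_{ij}=|x_i-x_j|,\quad\delta^2=\frac{n^{-4}}{4\pi}.
\]
This function is smooth on $S^n$. Let $\widetilde P$, $\widetilde I$ and $\widetilde X_t$ be the associated Gibbs law, Fisher information and flow, with $\widetilde X_0$ the elliptic zeros. Let $\nu$ be the law of $\widetilde X_\tau$. The use of a random time follows \cite{BCESZ}.

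\emph{The law $\nu$ has low energy.} The oscillation of $\widetilde H$ is $O(n^2\log n)$, so the initial entropy relative to $\widetilde P$ is $O(\beta n^2\log n)$. By \eqref{eq:diss} for $\widetilde X$ and the convexity of Fisher information, $\widetilde I(\nu)\lesssim\beta^2\log n$. A direct computation gives
\[
\Delta\widetilde H\le2\pi n-2\sum_{i\ne j}\frac{\delta^2}{(d_{ij}^2+\delta^2)^2}.
\]
By the analogue of \eqref{eq:fisher}, the last sum has $\nu$-mean $O(n)$. By Cauchy--Schwarz, $\sum_{i\ne j}\delta^2/(d_{ij}^2+\delta^2)$ has mean $O(\delta n^{3/2})=O(n^{-1/2})$. Hence
\[
\omega=e^{-\beta(H-\widetilde H)}=\prod_{i<j}\Big(1-\frac{\delta^2}{d_{ij}^2+\delta^2}\Big)^{\beta/2}\le1
\]
has $\nu$-mean $1-o(1)$.

Let $\nu_1$ be the law proportional to $\omega\nu$, so that $\TV(\nu,\nu_1)\to0$. Since ${\rm d}\nu_1/{\rm d}P$ is a constant multiple of ${\rm d}\nu/{\rm d}\widetilde P$, we have $I(\nu_1)\le2\widetilde I(\nu)$ for large $n$. If $c$ is small, Theorem~\ref{thm:lsi} with $\eps=1$ gives $D(\nu_1\|P)\le2n$. By Lemma~\ref{lem:energy} and Markov's inequality, $\cE_n\le\min\cE_n+n/\sqrt\beta$ with probability $1-o(1)$ under $\nu_1$, and hence under $\nu$.

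\emph{The steps follow the flow.} Let $h=n^{-14}$. During each interval $[jh,(j+1)h]$, replace the drift of $x_i$ by a fixed infinitesimal rotation. Choose the one that moves $x_i(jh)$ along a great circle with velocity $-\nabla_i\widetilde H$, evaluated at time $jh$. Rotations commute with $\Delta$, so at time $\tau$ the resulting process has the law of the output of the algorithm.

We have $|\nabla_i\widetilde H|\lesssim n/\delta$, and each pair force is $O(\delta^{-2})$-Lipschitz. During one interval, each point of $\widetilde X$ has mean square displacement $O(h/\beta+h^2n^2\delta^{-2})$. By Girsanov's theorem, the entropy of the law of $\widetilde X$ on $[0,n^2]$ relative to that of the modified process is
\[
O\big(\beta\cdot n^2\cdot n\cdot n^2\delta^{-4}\,(h/\beta+h^2n^2\delta^{-2})\big)=O(1/n).
\]
By Pinsker's inequality, the law of the output is within $o(1)$ of $\nu$ in total variation.\qed

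\end{document}
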